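\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Eg}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathscr F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Holes and Poisson statistics in discrete orbits]{Holes and Poisson statistics in discrete orbits of Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{horocycle flow, lattice surfaces, saddle connections, Poisson process}
\subjclass[2020]{37A17, 37D40, 11K60, 60G55}

\begin{abstract}
We show that the holonomy vectors of the saddle connections of a lattice surface are never relatively dense in the plane. Wu proved this for square-tiled surfaces, in response to a question of B.~Weiss. We settle the non-arithmetic case by finding a local limit law. A discrete planar orbit of a non-arithmetic lattice of $\SL(2,\R)$, seen from a random point far out on the ray through a typical long vector of the orbit, is asymptotically a Poisson process. The proof lifts the horocycle flow to congruence covers, and builds a martingale from the primes that divide the coordinates of the vectors.
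\end{abstract}

\maketitle

\section{Introduction}

The primitive vectors of $\Z^2$ form one orbit of $\SL(2,\Z)$. They have positive density in the plane, and yet the Chinese remainder theorem shows that they miss discs of every radius; see Herzog and Stewart \cite{HS}. Every lattice of $\SL(2,\R)$ with cusps has discrete orbits in the plane, and one can ask whether these also have large holes.

The question has a geometric source. Veech \cite{V89} showed that the holonomy vectors of the saddle connections of a lattice surface form a finite union of such orbits. B.~Weiss asked for which translation surfaces the holonomy vectors form a Delone set, that is, a set which is both uniformly discrete and relatively dense. Wu \cite{Wu} proved that this never happens for a lattice surface: relative density fails if the surface is arithmetic, and uniform discreteness fails if it is not. This left open whether the set can be relatively dense in the non-arithmetic case. We know of no later answer, even for the surface of the regular pentagon. We show that it cannot.

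Three terms are needed for the statement: (1) a {\em cusp vector} of a lattice $\Gamma\subset\SL(2,\R)$ is a nonzero vector fixed by a nontrivial unipotent element of $\Gamma$; (2) a lattice with cusps is {\em arithmetic} if it has a conjugate commensurable with $\SL(2,\Z)$; (3) a subset of the plane has {\em density} $\kappa$ if it has $(\kappa+o(1))\pi T^2$ points in the disc $B_T$ of radius $T$ about the origin. The orbits of cusp vectors are exactly the nonzero discrete orbits of $\Gamma$, and each has a positive density.

\begin{Thm}\label{t:main}
Let $\Gamma\subset\SL(2,\R)$ be a non-arithmetic lattice with cusps. Let $\Lambda$ be a finite union of $\Gamma$-orbits of cusp vectors, of density $\kappa>0$.

For each $v\in\Lambda$, the random set $\Lambda-sv$, with $s$ uniform in $[0,S]$, converges in distribution as $S\to\infty$ to a point process $\Xi_v$. There is a subset $\Lambda^*\subset\Lambda$, also of density $\kappa$, such that $\Xi_v$ converges in distribution to the Poisson process of intensity $\kappa$ as $v\to\infty$ in $\Lambda^*$.
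\end{Thm}

Thus holes of every size occur, and so does an approximate copy of every finite pattern.

\begin{Cor}\label{c:patterns}
In the setting of Theorem~\ref{t:main}, for all $R>0$ and all integers $k\ge0$,
\begin{equation}\label{e:freq}
\lim_{\substack{v\to\infty\\ v\in\Lambda^*}}\ \lim_{S\to\infty}\
\frac{\bigl|\{s\in[0,S]\,:\,\#(\Lambda\cap(sv+B_R))=k\}\bigr|}{S}
= e^{-\kappa\pi R^2}\,\frac{(\kappa\pi R^2)^k}{k!}\,.
\end{equation}
Furthermore, given distinct points $z_1,\dots,z_k$ in the interior of $B_R$ and $\varepsilon>0$, some translate of $\Lambda$ meets $B_R$ in exactly $k$ points, one within $\varepsilon$ of each $z_j$.
\end{Cor}

\begin{Cor}\label{c:surfaces}
For every lattice surface, there are discs of arbitrarily large radius that contain no holonomy vector of a saddle connection.
\end{Cor}

The arithmetic argument lists the integer points of a disc and removes each one with its own prime. A non-arithmetic orbit lies in no lattice of the plane, so there is no such list. Earlier local results on these orbits concern two or three points at a time. Besides Wu's close pairs, Bashan \cite{Ba} gives quantitative statements, and close triples for the golden L. Burrin and Fairchild \cite{BF} prove an integral formula for pairs and bound the number of close pairs. Information on pairs does not by itself produce a hole, since a random translate of $\Z^2$ under a random linear map has Poissonian pair correlation.

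Our starting point is the proof by Fisher and Schmidt \cite{FS} of Moeckel's theorem \cite{Mo} on continued fraction approximants. They lift a cross-section of a flow to a finite cover, where the return map becomes a skew product. The congruence class of a vector is then a coordinate in the fiber, and its distribution comes from the dynamics of the cover. They note that the construction applies to the horocycle flow. Heersink \cite{He} carried this out for the cross-section of Athreya and Cheung \cite{AC}.

We use these lifts as follows. Near the ray through $v$, the set $\Lambda$ is a union of many arithmetic progressions parallel to $v$, which we call rows. As the observer moves, a row of period $c$ goes by with frequency $1/c$. These frequencies may satisfy many rational relations, so the rows are not independent. However, the covers show that nearly every period is divisible by some prime from a long fixed list, and that no single prime divides many periods. We therefore reveal the position of the observer one prime at a time. Each step decides only a small share of the rows, and this turns estimates for pairs into a Poisson law. Non-arithmeticity is used once, to control rows with the same period.

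Revealing a random residue prime by prime is familiar from the work on covering systems of Hough \cite{Ho} and of Balister, Bollob\'as, Morris, Sahasrabudhe and Tiba \cite{BBMST}. It also appears in Harper's martingale treatment \cite{Ha} of random multiplicative functions. The martingale criterion for a Poisson law goes back to Freedman \cite{Fr}. Our use of Ratner's theory for a pair of incommensurable lattices follows Marklof and Str\"ombergsson \cite{MS}.

The method has a limitation: the limit along the ray must be taken first. We do not obtain the law of $\Lambda$ seen from a uniform point of a large disc.

\section{Background}

\subsection{Discrete orbits}
Let $G=\SL(2,\R)$ act on column vectors, let $e_1=(1,0)$ and $\T=\R/\Z$, and put
\[
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
a(Q)=\begin{pmatrix}Q&0\\0&1/Q\end{pmatrix}.
\]
Throughout, $\Gamma$ and $\Lambda$ are as in Theorem~\ref{t:main}. Integrals over quotients of $G$ by lattices are taken with respect to the invariant probability measure.

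The set $\Lambda$ has finitely many points in each bounded set. We use the following formula of Veech \cite{V89,V98}. If $\Gamma'\subset\Gamma$ has finite index and $\Lambda'\subset\Lambda$ is $\Gamma'$-invariant, then $\Lambda'$ has a density $\kappa(\Lambda')$, and
\begin{equation}\label{e:SV}
\int_{G/\Gamma'}\ \sum_{w\in\Lambda'}\varphi(gw)\,dg=\kappa(\Lambda')\int_{\R^2}\varphi
\qquad\text{for all }\varphi\in C_c(\R^2).
\end{equation}

\begin{Def}
Suppose that $n(1)\in\Gamma$. A {\em row} is a subset $\{(x+kc,c):k\in\Z\}$ of $\Lambda$ with $c\neq0$, that is, an orbit of $n(1)$ off the horizontal axis. We call $c$ its {\em height}. We write $I$ for the set of rows and $c_i$ for the height of $i\in I$.
\end{Def}

\begin{Lem}\label{l:bounded}
If $n(1)\in\Gamma$, then for each $X$ only finitely many rows have $|c_i|\le X$. In any case, for each $R$ there is a constant $C_R$ such that $\#(g\Lambda\cap B_R)\le C_R$ for all $g\in G$.
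\end{Lem}

\begin{proof}
A row with $|c_i|\le X$ meets $[-X,X]^2$, which gives the first statement. Applying it after a conjugation, we see that for each $w\in\Lambda$ the nonzero values of $|\det(w,w')|$, $w'\in\Lambda$, have a positive lower bound. As there are finitely many orbits, one bound $\delta$ serves for all $w$.

Hence two non-parallel vectors of $g\Lambda\cap B_R$ make an angle whose sine is at least $\delta/R^2$ in absolute value. An element of $\Gamma$ preserving the line of a cusp vector has eigenvalues $\pm1$, so each line through the origin contains at most two vectors from each orbit.
\end{proof}

In particular, the sum in \eqref{e:SV} is a bounded continuous function on $G/\Gamma'$.

\subsection{Horocycle flow}
The horocycle flow is left multiplication by $n(t)$. We need two equidistribution theorems.

\begin{Thm}[Sarnak; Ratner, Shah]\label{t:equi}\
\begin{enumerate}
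\item If $\Gamma'$ is a lattice, $N>0$, and $F$ is bounded and continuous on $G/\Gamma'$, then
\[
\lim_{Q\to\infty}\frac1N\int_0^N F\bigl(a(Q)n(b)\Gamma'\bigr)\,db=\int F\,.
\]
\item If $\Gamma_1,\Gamma_2$ are lattices whose intersection is not a lattice, and $F$ is bounded and continuous on $G/\Gamma_1\times G/\Gamma_2$, then
\[
\lim_{Q\to\infty}\int_0^1 F\bigl(a(Q)n(b)\Gamma_1,\,a(Q)n(b)\Gamma_2\bigr)\,db=\int F\,.
\]
\end{enumerate}
\end{Thm}

For (1), see \cite{Sa,EM}. In (2), the only connected Lie subgroups of $G\times G$ containing the diagonal are the diagonal and the whole group. By Ratner's theorem \cite{Ra}, the orbit of the base point under the diagonal is therefore dense, and \cite[Theorem 1.4]{Sh} applies. In both parts, if $F$ is bounded and only upper semicontinuous, then the upper limit is at most $\int F$.

By a theorem of Margulis \cite[Chapter IX]{Ma}, a non-arithmetic lattice has finite index in its commensurator. So if $n(1)\in\Gamma$, there is a positive integer $h$ such that
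\begin{equation}\label{e:comm}
\Gamma\cap n(t)\,\Gamma\, n(-t)\ \text{ is a lattice only when }\ t\in h^{-1}\Z\,.
\end{equation}

\subsection{Point processes}
A sequence of point processes in $\R^2$ converges in distribution to a given one exactly when the Laplace functionals $\E\exp(-\sum_z f(z))$ converge to that of the limit for every nonnegative $f\in C_c(\R^2)$; see \cite[Chapter 4]{Ka}. The sum is over the points of the process. For the Poisson process of intensity $\kappa$, the functional equals $e^{-\mu}$, where
\begin{equation}\label{e:mu}
\varphi=1-e^{-f},\qquad \mu=\kappa\int_{\R^2}\varphi\,.
\end{equation}

We use the following conditional form of Freedman's criterion \cite{Fr}.

\begin{Lem}\label{l:mart}
Let $\F_0\subset\dots\subset\F_r$ be $\sigma$-algebras. For $1\le j\le r$, let $Y_j$ be $\F_j$-measurable with values in $[0,1]$. Put $\beta_j=\E[Y_j\mid\F_{j-1}]$ and $\beta=\sum_j\beta_j$. Then for every $\mu\ge0$,
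\[
\E\,\Bigl|\,\E\Bigl[\prod_j(1-Y_j)\Bigm|\F_0\Bigr]-e^{-\mu}\Bigr|
\ \le\ 3\,\E|\beta-\mu|+3\sum_j\E\beta_j^2\,.
\]
\end{Lem}

\begin{proof}
Let $\epsilon_j$ be the indicator of the event $\beta_1+\dots+\beta_j\le\mu+1$, which lies in $\F_{j-1}$. Put $W_0=1$ and
\[
W_j=W_{j-1}(1-\epsilon_jY_j)\,e^{\epsilon_j\beta_j},
\]
so that $0\le W_j\le e^{\mu+1}$. Since $1-x^2\le(1-x)e^x\le1$ on $[0,1]$,
\[
0\le W_{j-1}-\E[W_j\mid\F_{j-1}]\le e^{\mu+1}\beta_j^2\,.
\]
Summing over $j$ gives $\E\,|\E[e^{-\mu}W_r\mid\F_0]-e^{-\mu}|\le e\sum_j\E\beta_j^2$.

It remains to compare $e^{-\mu}W_r$ with $\Pi=\prod_j(1-Y_j)$. If $\beta\le\mu+1$, they differ by $\Pi\,|e^{\beta-\mu}-1|\le2|\beta-\mu|$. If $\beta>\mu+1$, both lie in $[0,e]$, so they differ by at most $e|\beta-\mu|$.
\end{proof}

\section{Lifting to congruence covers}

We may conjugate $\Gamma$ by an element of $G$ and move $\Lambda$ accordingly. In this way any chosen vector of $\Lambda$ can be sent to the positive horizontal axis, and a second cusp vector to the vertical axis. After a further diagonal conjugation,
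\begin{equation}\label{e:normal}
n(1)\in\Gamma\qquad\text{and}\qquad\begin{pmatrix}1&0\\ \tau&1\end{pmatrix}\in\Gamma\quad\text{for some }\tau\ne0 .
\end{equation}
We assume \eqref{e:normal} from now until the end of Section~\ref{s:dist}.

Choose one vector from each orbit in $\Lambda$. Let $\mathscr R\subset\R$ be the ring generated by the coordinates of these vectors, the inverses of their nonzero coordinates, $1/\tau$, and the entries of a finite generating set of $\Gamma$. Then $\Gamma\subset\SL(2,\mathscr R)$, and the two coordinates of any $w\in\Lambda$ lie in $\mathscr R$ and generate the unit ideal. Let $K$ be the field of fractions of $\mathscr R$. It need not be a number field.

Call a prime $p$ {\em admissible} if some embedding $K\to\Q_p$ takes $\mathscr R$ into $\Z_p$. The following is Cassels' embedding theorem \cite{Ca}, in the form given by its proof.

\begin{Lem}\label{l:primes}
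The sum of the reciprocals of the admissible primes diverges.
\end{Lem}

\begin{proof}
Write $K=\Q(x)(y)$, where $x=(x_1,\dots,x_d)$ is a transcendence basis and the minimal polynomial $P(x,Y)$ of $y$ is monic with coefficients in $\Z[x]$. There is a nonzero $D\in\Z[x]$, divisible by the discriminant of $P$, with $\mathscr R\subset\Z[x,1/D][y]$. Choose $x^0\in\Z^d$ with $D(x^0)\ne0$.

By Chebotarev's theorem, the primes $p\nmid D(x^0)$ for which $P(x^0,Y)$ has a root modulo $p$ have positive density. For such $p$, choose $\xi\in x^0+p\Z_p^d$ with algebraically independent coordinates. The root modulo $p$ is simple, so it lifts to a root of $P(\xi,Y)$ in $\Z_p$. Sending $x$ to $\xi$ and $y$ to this root gives the embedding.
\end{proof}

Fix one embedding for each admissible $p$, and let $\ord_p$ be the resulting valuation of $K$. Given distinct admissible primes $p_1,\dots,p_r$, put $N=(p_1\cdots p_r)^2$. The embeddings define a reduction map $\mathscr R\to\Z/N\Z$. Powers of the two matrices in \eqref{e:normal} reduce to all of the elementary matrices. Hence $\Gamma$ maps onto $\SL(2,\Z/N\Z)$; let $\Gamma(N)$ be the kernel.

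The construction of \cite{FS} now takes the following form. The cosets $g\Gamma$ such that $g\Lambda$ contains a vector $(0,y)$ with $0<y\le1$ form a cross-section for the horocycle flow. The crossings of the closed horocycle $a(Q)n(b)\Gamma$ come from the rows with heights in $(0,Q]$. Let $\mathscr A\subset G$ be a Borel set of representatives for the cross-section, and write a first return as $n(t)A=A'\gamma$ with $A,A'\in\mathscr A$ and $\gamma\in\Gamma$. On $G/\Gamma(N)$ the return map is then the skew product
\[
(A,\xi)\mapsto(A',\gamma\xi)\qquad\text{on}\quad \mathscr A\times\SL(2,\Z/N\Z).
\]
The residue of the vector that causes a crossing is read from the fiber, which carries counting measure. The next result is the count that this gives, with flow boxes replaced by continuous weights.

\begin{Prop}\label{p:residues}
Let $C\subset\Z/N\Z$, and let $\Lambda^C$ be the set of $w\in\Lambda$ whose second coordinate reduces into $C$. Let $d(C)$ be the proportion of the unimodular vectors of $(\Z/N\Z)^2$ with second coordinate in $C$. Then for all $\varphi\in C_c(\R^2)$,
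\[
\lim_{Q\to\infty}\int_0^1\sum_{w\in\Lambda^C}\varphi\bigl(a(Q)n(b)w\bigr)\,db=d(C)\,\kappa\int_{\R^2}\varphi\,.
\]
\end{Prop}

\begin{proof}
The set $\Lambda^C$ is invariant under $n(1)$ and under $\Gamma(N)$. So we may average over $b\in[0,N]$, which is a closed horocycle in $G/\Gamma(N)$. By Theorem~\ref{t:equi}(1) and \eqref{e:SV}, the limit is $\kappa(\Lambda^C)\int\varphi$.

For a unimodular vector $\rho$ modulo $N$, let $\Lambda_\rho$ be the set of $w\in\Lambda$ that reduce to $\rho$. These sets partition $\Lambda$, and $\gamma\Lambda_\rho=\Lambda_{\gamma\rho}$ for $\gamma\in\Gamma$. Right multiplication by $\gamma$ preserves the measure on $G/\Gamma(N)$, so \eqref{e:SV} gives $\kappa(\Lambda_{\gamma\rho})=\kappa(\Lambda_\rho)$. Since $\SL(2,\Z/N\Z)$ is transitive on unimodular vectors, all of the $\Lambda_\rho$ have the same density. Thus $\kappa(\Lambda^C)=d(C)\kappa$.
\end{proof}

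\section{Rows and pairs of rows}

A horizontal translation acts on each row as a shear:
\[
i-se_1=n(-s/c_i)\,i\,.
\]
The set $n(u)\,i$ depends only on $u\in\T$. Let $\chi:K\to\T$ be a random homomorphism, distributed by Haar measure on the dual of the countable additive group $K$. Put
\[
\Xi=\bigcup_{i\in I}\,n\bigl(-\chi(1/c_i)\bigr)\,i\,.
\]

\begin{Lem}\label{l:ray}
If $s$ is uniform in $[0,S]$, then $\Lambda-se_1$ converges in distribution to $\Xi$ as $S\to\infty$. Moreover, for all $g\in G$,
\begin{equation}\label{e:intensity}
\E\,\#(g\Xi\cap B_R)\le C_R\,.
\end{equation}
\end{Lem}

\begin{proof}
Fix $f\in C_c(\R^2)$. The finitely many points of $\Lambda$ on the horizontal axis play no role once $s$ is large. By Lemma~\ref{l:bounded}, the sum of $f$ over $\Lambda-se_1$ is then a continuous function of finitely many of the phases $s/c_i\in\T$. The joint law of these phases tends to that of the $\chi(1/c_i)$, by Weyl's criterion. Indeed, on both sides the limiting Fourier coefficient at $(k_i)$ is $1$ if $\sum k_i/c_i=0$, and is $0$ otherwise.

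Each $\chi(1/c_i)$ is uniform on $\T$. So the expectation in \eqref{e:intensity} is at most $\int_0^1\#(g\,n(b)\Lambda\cap B_R)\,db\le C_R$.
\end{proof}

One further shear makes rows of different heights independent in pairs. Let $b$ be uniform on $\T$ and independent of $\chi$, and put
\[
U_i=b-\chi(1/c_i).
\]

\begin{Lem}\label{l:indep}
Each $U_i$ is uniform on $\T$. If $c_i\ne c_{i'}$, then $U_i$ and $U_{i'}$ are independent.
\end{Lem}

\begin{proof}
The first statement is clear. For integers $k,l$, the mean of $\exp\bigl(2\pi\sqrt{-1}\,(kU_i+lU_{i'})\bigr)$ vanishes unless $k+l=0$ and $k/c_i+l/c_{i'}=0$. When $c_i\neq c_{i'}$, this forces $k=l=0$.
\end{proof}

Rows of the same height move together, and must be handled geometrically. Given a nonnegative $\varphi\in C_c(\R^2)$ and $Q>0$, define functions on $\T$ by
\begin{equation}\label{e:Phi}
\Phi_i(u)=\sum_{w\in i}\varphi\bigl(a(Q)n(u)w\bigr).
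\end{equation}
For $0\le t<1$, let
\[
D_Q(t)=\sum_{c_i=c_{i'}}\ \int_\T\Phi_i(u)\,\Phi_{i'}(u+t)\,du\,.
\]
The sum is over ordered pairs of rows of equal height, and the pairs with $i=i'$ are omitted when $t=0$.

\begin{Lem}\label{l:sameHeight}
If $t=0$, or if $t\notin h^{-1}\Z$ with $h$ as in \eqref{e:comm}, then $D_Q(t)\to0$ as $Q\to\infty$.
\end{Lem}

\begin{proof}
Suppose that $t\notin h^{-1}\Z$. Define
\[
F(g\Gamma,g'\Gamma)=\sum\varphi(gw)\,\varphi(g'w'),
\]
where the sum is over the pairs $w,w'\in\Lambda$ such that $gw$ and $g'w'$ have the same second coordinate. This function is bounded, by Lemma~\ref{l:bounded}. Locally it is a finite sum of nonnegative continuous functions times indicators of closed sets, so it is upper semicontinuous. For fixed $w,w'$ the condition on $(g,g')$ defines a null set, so $F=0$ almost everywhere. Now
\[
D_Q(t)\le\int_0^1F\bigl(a(Q)n(u)\Gamma,\ a(Q)n(u)n(t)\Gamma\bigr)\,du\,.
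\]
By \eqref{e:comm}, Theorem~\ref{t:equi}(2) applies to $\Gamma$ and $n(t)\Gamma n(-t)$. The upper limit of the right side is therefore at most $\int F=0$.

For $t=0$, let $F(g\Gamma)$ be the sum of $\varphi(gw)\varphi(gw')$ over the pairs $w\neq w'$ such that $g(w-w')$ is horizontal. This function is again bounded, upper semicontinuous and zero almost everywhere. Apply Theorem~\ref{t:equi}(1).
\end{proof}

\section{Distribution of the orbit along periodic rays}\label{s:dist}

Fix a nonnegative $f\in C_c(\R^2)$, and let $\varphi$ and $\mu$ be as in \eqref{e:mu}. For $g\in G$, we measure the distance of $g\Xi$ from the Poisson process by
\[
\Delta_f(g)=\Bigl|\,\E\exp\Bigl(-\sum_{z\in\Xi}f(gz)\Bigr)-e^{-\mu}\Bigr|\,.
\]
Since $n(1)\Xi=\Xi$, this is a function on $G/n(\Z)$.

\begin{Prop}\label{p:poisson}
We have $\displaystyle\lim_{Q\to\infty}\int_0^1\Delta_f\bigl(a(Q)n(b)\bigr)\,db=0$.
\end{Prop}

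\begin{proof}
Consecutive points of $a(Q)n(u)\,i$ are at distance $Q|c_i|$, and the $|c_i|$ have a positive lower bound. So for large $Q$, each sum \eqref{e:Phi} has at most one nonzero term. Put $X_i=\Phi_i(U_i)$. Then $0\le X_i\le1$, only finitely many $X_i$ are not identically zero, and
\[
\exp\Bigl(-\sum_{z\in\Xi}f\bigl(a(Q)n(b)z\bigr)\Bigr)=\prod_{i\in I}(1-X_i).
\]
The integral in the statement is thus
\begin{equation}\label{e:goal}
J_Q=\E\,\Bigl|\,\E\Bigl[\prod_{i\in I}(1-X_i)\Bigm| b\Bigr]-e^{-\mu}\Bigr|\,.
\end{equation}

\smallskip
{\em Sorting the rows.} Fix admissible primes $h<p_1<\dots<p_r$. For $1\le j\le r$, let
\[
I_j=\{\,i\in I\,:\ \ord_{p_j}(c_i)=1,\ \text{ and }\ord_{p_l}(c_i)=0\text{ for all }l>j\,\}.
\]
These sets are disjoint. Let $I_0$ consist of the remaining rows. Membership in each $I_j$ is decided by the residue of $c_i$ modulo $N=(p_1\cdots p_r)^2$. By Proposition~\ref{p:residues},
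\begin{equation}\label{e:masses}
m_j:=\sum_{i\in I_j}\E X_i\ \longrightarrow\ d_j\,\mu\qquad(0\le j\le r)
\end{equation}
as $Q\to\infty$, where $d_j$ is the corresponding proportion of unimodular vectors. (Points on the horizontal axis contribute nothing for large $Q$.)

Among the unimodular vectors modulo $p^2$, the second coordinate is divisible by $p$ with frequency $1/(p+1)$, and by $p^2$ with frequency $1/(p^2+p)$. Distinct primes are independent. Hence $\sum_{j\geq 0}d_j=1$ and
\begin{equation}\label{e:dj}
d_j\le\frac1{p_1}\quad(j\ge1),\qquad\qquad
d_0\le\prod_{j=1}^r\Bigl(1-\frac1{p_j+1}\Bigr)+\frac1{p_1}\,.
\end{equation}

\smallskip
{\em The filtration.} Define additive subgroups $A_0\subset\dots\subset A_r=K$ by
\[
A_j=\{\,\omega\in K\,:\ \ord_{p_l}(\omega)\ge0\text{ for all }l>j\,\}.
\]
Let $\F_j$ be generated by $b$ and the restriction of $\chi$ to $A_j$.

Let $i\in I_j$ with $j\ge1$. Then $1/c_i\in A_j$, so $X_i$ is $\F_j$-measurable. Also $1/c_i\notin A_{j-1}$, while $p_j/c_i\in A_{j-1}$. Thus $1/c_i$ has order exactly $p_j$ in $K/A_{j-1}$. Conditioning on $\F_{j-1}$ amounts to averaging over the translates $\chi+\psi$, with $\psi$ Haar distributed on the characters of $K/A_{j-1}$. The value $\psi(1/c_i)$ is uniform on $p_j^{-1}\Z/\Z$. Therefore
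\begin{equation}\label{e:cond}
\bar X_i:=\E[X_i\mid\F_{j-1}]=\frac1{p_j}\sum_{k=0}^{p_j-1}\Phi_i\Bigl(U_i+\frac k{p_j}\Bigr).
\end{equation}
In particular, $\bar X_i$ is a function of $U_i$ alone.

For $1\le j\le r$, put
\[
Y_j=1-\prod_{i\in I_j}(1-X_i),\qquad
\beta_j=\E[Y_j\mid\F_{j-1}],\qquad
\alpha_j=\sum_{i\in I_j}\bar X_i\,.
\]
Note that $\E\alpha_j=m_j$. In the rest of the proof, sums over $j$ run from $1$ to $r$.

\smallskip
{\em Second moments.} We have
\[
0\le\sum_{i\in I_j}X_i-Y_j\le\sum_{\substack{i,i'\in I_j\\ i\ne i'}}X_iX_{i'}\,.
\]
Hence $\beta_j\le\alpha_j$. Using Lemma~\ref{l:indep} for the pairs of different heights, we also find
\begin{equation}\label{e:doubles}
\sum_j\E(\alpha_j-\beta_j)\le\sum_jm_j^2+D_Q(0).
\end{equation}

Rows of equal height lie in the same $I_j$, and have the same $U_i$. For two such rows, \eqref{e:cond} gives
\[
\E\,\bar X_i\bar X_{i'}=\frac1{p_j}\sum_{k=0}^{p_j-1}\int_\T\Phi_i(u)\,\Phi_{i'}\Bigl(u+\frac k{p_j}\Bigr)du\,.
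\]
Let $V$ be the sum of these quantities over all ordered pairs of rows of equal height outside $I_0$. The term with $i=i'$ and $k=0$ is at most $\E X_i/p_1$, because $\Phi_i\le1$. Every other term occurs in some $D_Q(k/p_j)$. Thus
\[
V\le\frac1{p_1}\sum_jm_j+\sum_j\sum_{k=0}^{p_j-1}D_Q(k/p_j)\,.
\]
Since $p_j>h$, no $k/p_j$ with $0<k<p_j$ lies in $h^{-1}\Z$. By Lemma~\ref{l:sameHeight}, \eqref{e:masses} and \eqref{e:dj},
\begin{equation}\label{e:small}
D_Q(0)\to0,\qquad
\limsup_{Q\to\infty}V\le\frac\mu{p_1},\qquad
\limsup_{Q\to\infty}\sum_jm_j^2\le\frac{\mu^2}{p_1}\,.
\end{equation}

By Lemma~\ref{l:indep}, the variables $\bar X_i$ and $\bar X_{i'}$ are independent whenever $c_i\neq c_{i'}$. So both $\Var(\sum_j\alpha_j)$ and $\sum_j\Var(\alpha_j)$ are at most $V$. Together with \eqref{e:doubles}, this gives
\begin{align*}
\E\Bigl|\sum_j\beta_j-\mu\Bigr|&\le\sum_jm_j^2+D_Q(0)+\sqrt V+\Bigl|\sum_jm_j-\mu\Bigr|\,,\\
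\sum_j\E\beta_j^2&\le\sum_j\E\alpha_j^2\le\sum_jm_j^2+V.
\end{align*}

\smallskip
{\em Conclusion.} Dropping the rows of $I_0$ replaces the product in \eqref{e:goal} by $\prod_j(1-Y_j)$, and changes it by at most $m_0$ in mean. Since $b$ is $\F_0$-measurable, Lemma~\ref{l:mart} bounds what remains. With \eqref{e:masses} and \eqref{e:small}, we obtain
\[
\limsup_{Q\to\infty}J_Q\ \le\ 4d_0\mu+3\Bigl(\frac{2\mu^2+\mu}{p_1}+\sqrt{\frac{\mu}{p_1}}\,\Bigr).
\]
The left side does not depend on the primes. By Lemma~\ref{l:primes} and \eqref{e:dj}, the right side is as small as we wish if we take first $p_1$ and then $r$ large, using consecutive admissible primes.
\end{proof}

It remains to pass from a random shear to the elements of $\Gamma$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
A fixed element of $G$ preserves the Poisson process, and takes sets of density zero to sets of density zero. So we may treat the orbits in $\Lambda$ one at a time. We assume that \eqref{e:normal} holds and that $v=\gamma v_0$, with $\gamma\in\Gamma$ and $v_0$ a fixed positive multiple of $e_1$. Then $\Lambda-sv=\gamma(\Lambda-sv_0)$. By Lemma~\ref{l:ray}, the limit $\Xi_v$ exists and has the law of $\gamma\Xi$.

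Write $g=k\,a(Q)n(b)$ with $k$ a rotation, so that $|ge_1|=Q$. Haar measure on $G/n(\Z)$ is $Q\,dk\,dQ\,db$, with $0\le b<1$. Apply Proposition~\ref{p:poisson} to each function $f\circ k$. As $\Delta_f\le1$, dominated convergence gives
\begin{equation}\label{e:avg}
\int_{\{g\in G/n(\Z)\,:\,|ge_1|\le T\}}\Delta_f(g)\,dg=o(T^2).
\end{equation}

For $g_0$ near the identity, $f\circ g_0$ is supported in a fixed disc $B_R$. By \eqref{e:intensity},
\[
|\Delta_f(g_0g)-\Delta_f(g)|\le C_R\,\|f\circ g_0-f\|_\infty\qquad\text{for all }g\in G.
\]
Given $\varepsilon>0$, choose a neighborhood $\mathscr O$ of the identity on which the right side is less than $\varepsilon/2$. Shrink $\mathscr O$ so that its elements have operator norm at most $2$, and so that the sets $\mathscr O\gamma$, $\gamma\in\Gamma$, are disjoint. Distinct cosets $\gamma\, n(\Z)$ then give disjoint subsets of $G/n(\Z)$, all of the same positive measure. If $|\gamma e_1|\le T$ and $\Delta_f(\gamma)>\varepsilon$, then $|ge_1|\le2T$ and $\Delta_f(g)>\varepsilon/2$ on $\mathscr O\gamma$. By \eqref{e:avg}, there are $o(T^2)$ such cosets. That is, the vectors $\gamma v_0$ with $\Delta_f(\gamma)>\varepsilon$ have density zero.

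Finally, choose a sequence $f_1,f_2,\dots$ which, for every integer $R$, contains a uniformly dense subset of the nonnegative continuous functions supported in $B_R$. Let $E_l$ be the set of $\gamma v_0$ such that $\Delta_{f_j}(\gamma)>1/l$ for some $j\le l$. These sets increase with $l$, and each has density zero. Choose $T_l\uparrow\infty$ with $\#(E_l\cap B_T)\le T^2/l$ for all $T\ge T_l$. For each $l$, remove from the orbit the vectors of $E_l$ with $T_l\le|v|<T_{l+1}$. The removed set has density zero. Along the remaining vectors, $\Delta_{f_j}(\gamma)\to0$ for every $j$. By \eqref{e:intensity}, the same then holds for every $f$.
\end{proof}

\section{Lattice surfaces and Hecke groups}

\begin{proof}[Proof of Corollary~\ref{c:patterns}]
Each row of $\Xi_v$ lies on a fixed line and has a uniformly distributed phase. So a given circle almost surely contains no point of $\Xi_v$. The same is true of the Poisson process. Hence the joint laws of the numbers of points in finitely many discs converge in both of the limits of Theorem~\ref{t:main}. With one disc, this is \eqref{e:freq}.

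For the second statement, take disjoint discs in $B_R$ of radius less than $\varepsilon$ about the $z_j$. With positive probability, the Poisson process has one point in each of them and no other point in $B_R$. So for large $v\in\Lambda^*$, the set $\Lambda-sv$ has this property for a positive proportion of $s$.
\end{proof}

A {\em lattice surface} is a compact translation surface, with a nonempty finite set of singular or marked points, such that the derivatives of the orientation-preserving affine automorphisms preserving this set form a lattice $\Gamma\subset G$.

\begin{proof}[Proof of Corollary~\ref{c:surfaces}]
By Veech \cite{V89}, the set $\Lambda$ of holonomy vectors is a finite union of $\Gamma$-orbits of cusp vectors. If $\Gamma$ is not arithmetic, apply Corollary~\ref{c:patterns} with $k=0$.

The arithmetic case is Wu's \cite{Wu}, and we recall the argument. By Gutkin and Judge \cite{GJ}, after a linear change of coordinates we have $\Lambda\subset\Z^2$, with $\Gamma$ commensurable to $\SL(2,\Z)$. There are finitely many orbits, so the greatest common divisor of the two coordinates is bounded on $\Lambda$. Give each $z\in\Z^2\cap B_R$ its own prime $p_z$ exceeding this bound. Choose $t\in\Z^2$ with $t\equiv-z\pmod{p_z}$ for all such $z$. Then $t+B_R$ misses $\Lambda$.
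\end{proof}

The constants are explicit for the groups behind Rosen's continued fractions \cite{Ro}.

\begin{Eg}
Let $\lambda=2\cos(\pi/m)$ with $m\geq3$. The Hecke group $\Gamma_m$ is generated by $n(\lambda)$ and the rotation by $\pi/2$. It is non-arithmetic for $m\notin\{3,4,6\}$. The orbit $\Lambda=\Gamma_me_1$ consists of the numerator--denominator pairs of the cusps of $\Gamma_m$. The covolume of $\Gamma_m$ in the hyperbolic plane is $\pi(1-2/m)$, and the density of $\Lambda$ is
\[
\kappa=\frac{2\lambda m}{\pi^2(m-2)}\,.
\]
For $m=5$, up to scale, $\Lambda$ is one of the two orbits of holonomy vectors of the golden L. Here $\kappa\pi=10\lambda/(3\pi)\approx1.717$. So along the ray through a typical long vector of $\Lambda$, about $18\%$ of the unit discs centered on the ray contain no point of $\Lambda$.
\end{Eg}

\section{Further remarks}

The hypothesis of non-arithmeticity cannot be dropped from Theorem~\ref{t:main}, since the primitive vectors of $\Z^2$ are uniformly discrete. In that case the step that fails is Lemma~\ref{l:sameHeight}: every $n(k/p)$ commensurates $\SL(2,\Z)$, and the shifts in \eqref{e:cond} essentially permute the rows of a given height.

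The proof is unchanged if $f$ is also allowed to depend on the orbit to which a vector belongs. Thus distinct orbits give independent Poisson processes in the limit. In particular, let $\Gamma$ be non-arithmetic with one cusp, and let $H$ be a subgroup of finite index containing $-1$. Label each vector of a discrete $\Gamma$-orbit by the cusp of $H$ that it represents. The limiting labels are then independent, with probabilities given by the relative cusp widths. This is a local counterpart of Moeckel's theorem.

We do not know whether one can take $\Lambda^*=\Lambda$ in Theorem~\ref{t:main}. The random shear in Lemma~\ref{l:indep} is needed only for rows whose heights are distinct but have a rational ratio, so the question is one about such pairs of rows.

\end{document}
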